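\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}

\title{High-dimensional CLT Beyond the $n^{-1/2}$-rate:\\ Edgeworth Expansions of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Edgeworth expansions of every order, uniformly over rectangles, for sums of independent random vectors in $\R^p$ with $\log^3p\le n^{1-\epsilon}$. With $\ell$ correction terms the remainder is $(\log^3p/n)^{(\ell+1)/2}$, which is optimal. Cram\'er's condition is needed only for the $\ell$-dimensional marginals, and this number cannot be lowered. The covariance matrix may be singular, provided its principal submatrices of a fixed size are well conditioned. These assumptions pass to the empirical distribution, so the expansions also hold for Efron's bootstrap. As a consequence, two-sided simultaneous bootstrap intervals have coverage error of order $\log^4(pn)/n$.
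\end{abstract}

\section{Introduction}\label{sec:intro}

In fixed dimension, the accuracy of the normal approximation is understood at two levels. The Berry--Esseen theorem bounds the error by a multiple of $n^{-1/2}$. Under Cram\'er's non-lattice condition, the Edgeworth expansion identifies the error to any order \citep{BR}. The second level explains why one inferential procedure is more accurate than another, and the theory of the bootstrap rests on it \citep{Hall92}.

For rectangles in $\R^p$ with $p\gg n$, the first level is now nearly complete. The rates $n^{-1/8}$, $n^{-1/6}$ and $n^{-1/4}$, up to logarithms, were obtained by \citet{CCK13,CCK17} and \citet{CCKK22}. For non-degenerate covariance matrices, \citet{Lopes} and \citet{KR} reached $n^{-1/2}$. The sharp order $(\log^3p/n)^{1/2}$ for bounded summands was found by \citet{CCK23} up to a factor $\log n$, which \citet{AL} removed. \citet{FKLZ} required only that any three coordinates be non-degenerate. Following \citet{GZ}, the papers of \citet{LM} and \citet{CCKK26} gave near $n^{-1/2}$ rates for arbitrary covariances.

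Much less is known at the second level. The classical proof inverts a $p$-dimensional characteristic function and is of no use when $p\gg n$. In that regime the empirical distribution also lives on a proper affine subspace, so it violates Cram\'er's condition in the strongest possible way. \citet{CCK23} obtained an $n^{-1}$ rate for unskewed summands that contain a Gaussian component. The most general result we know is that of \citet{Koike}, who proved an expansion with one correction term for non-degenerate summands that admit Stein kernels. Neither result applies to a discrete law, and so neither applies to Efron's bootstrap.

In this paper we prove an Edgeworth expansion over rectangles
\begin{enumerate}
\item to every order $\ell$, with the optimal remainder, whenever $\log^3p\le n^{1-\epsilon}$;
\item under Cram\'er's condition on the $\ell$-dimensional marginals only, so that one correction term requires only that each single coordinate be non-lattice;
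\item under non-degeneracy of a fixed number of coordinates at a time;
\item for non-identically distributed summands with finitely many moments, all assumptions being averaged over the sample.
\end{enumerate}
Our motivation is simultaneous inference. Low-dimensional marginals can be estimated uniformly well even if $p\gg n$, so our assumptions are inherited by the empirical distribution. They also cover the vectors that arise in series estimation, whose joint law is far from smooth. An example is $X=(\sqrt2\cos 2\pi jU)_{j\le p}$ with $U$ uniform on $[0,1]$, which is supported on a curve.

Section~\ref{sec:main} states the main result, its optimality and its consequences for the bootstrap, and Section~\ref{sec:sketch} outlines the proof. Section~\ref{sec:compare} compares the result with that of \citet{Koike}, and Section~\ref{sec:concl} lists open questions. The main proof is in Section~\ref{sec:proof}. The lemmas and the remaining theorems are proved in the appendices.

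\paragraph{Notation.} The $j$-th coordinate of a vector $x$ is $x(j)$, and $|x|$ is its Euclidean norm. A vector is $s$-sparse if at most $s$ of its coordinates are nonzero. A rectangle is a product of intervals. For a tensor $\chi$ of order $r$, $\|\chi\|_\infty$ is the largest absolute entry and
\[
\chi(\partial)=\sum_{j_1,\dots,j_r}\chi_{j_1\cdots j_r}\partial_{j_1}\cdots\partial_{j_r}.
\]
We write $\|\nabla^rf\|_1=\sum_{j_1,\dots,j_r}|\partial_{j_1}\cdots\partial_{j_r}f|$, so that $|\chi(\partial)f|\le\|\chi\|_\infty\|\nabla^rf\|_1$. The imaginary unit is $\ii$.

\section{Main Result}\label{sec:main}

Let $X_1,\dots,X_n$ be independent centered random vectors in $\R^p$, and set
\[
W=\frac1{\sqrt n}\sum_{i=1}^nX_i,\qquad \Sigma=\E[WW^\top],\qquad G\sim N(0,\Sigma),\qquad F_A(y)=\P(G+y\in A).
\]
Let $\chi_r$ be the average of the $r$-th cumulant tensors of $X_1,\dots,X_n$. Define differential operators $\mathcal P_l$ by the formal identity $\exp\{\sum_{r\ge3}u^{r-2}\chi_r(\partial)/r!\}=\sum_{l\ge0}u^l\mathcal P_l$. The Edgeworth expansion with $\ell$ correction terms is
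\[
\Psi_\ell(A)=\sum_{l=0}^\ell n^{-l/2}\,\mathcal P_lF_A(0)=\P(G\in A)+\frac{\chi_3(\partial)F_A(0)}{6\sqrt n}+\cdots.
\]
If $\Sigma$ is invertible, this is the integral over $A$ of the usual Edgeworth density. Lemma~\ref{lem:gauss} shows that it is well defined under our assumptions in the singular case too.

Fix $K\ge1$, $b>0$ and $\epsilon\in(0,1)$. Throughout, $L$ is a number such that
\[
L\ge\log(ep)\qquad\text{and}\qquad L^3\le n^{1-\epsilon}.
\]
We use a moment condition, a non-degeneracy condition and a Cram\'er condition.
\begin{itemize}
\item[(M$_k$)] $\max_j\frac1n\sum_i\E|X_i(j)|^r\le KL^{r-3}$ for $3\le r\le k$, and $\frac1n\sum_i\E\|X_i\|_\infty^k\le K(n^{1-\epsilon}/L)^{k/2}$.
\item[(N$_k$)] $t^\top\Sigma t\ge b|t|^2$ for every $k$-sparse $t$.
\item[(C$_{s,T}$)] $\frac1n\sum_i|\E e^{\ii\langle t,X_i\rangle}|\le1-b$ for every $s$-sparse $t$ with $1\le|t|\le T$.
\end{itemize}
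Condition (M$_k$) holds for every $k$, with $L=\log(ep)$, if the coordinates are uniformly sub-exponential. Condition (C$_{0,T}$) is void.

\begin{thm}\label{thm:main}
Let $0\le s\le\ell$ be integers. There exist an integer $k=k(\ell,\epsilon)$ and a constant $C=C(\ell,\epsilon,K,b)$ such that, under \emph{(M$_k$)}, \emph{(N$_k$)} and \emph{(C$_{s,T}$)} with $T=n^{s/2}$,
\begin{equation}\label{eq:main}
\sup_{A\text{ rectangle}}\big|\P(W\in A)-\Psi_\ell(A)\big|\le C\left(\frac{L^3}{n}\right)^{(\ell+1)/2}+C\left(\frac Ln\right)^{(s+1)/2}.
\end{equation}
\end{thm}

For $s=\ell$, the bound is the classical remainder $n^{-(\ell+1)/2}$ with $n$ replaced by $n/L^3$. There is no additional power of $\log n$. If $A=-A$, then $F_A$ is even and $\Psi_1(A)=\P(G\in A)$. Hence the Gaussian approximation of $\|W\|_\infty$ has error $L^3/n$ under Cram\'er's condition on single coordinates.

The theorem is informative for lattice laws as well. With $s=0$, it says that Edgeworth corrections reduce the error from $L^{3/2}/\sqrt n$ to $\sqrt{L/n}$ without any smoothness assumption. This gain has no counterpart in fixed dimension.

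\paragraph{Optimality of the Remainder and of the Cram\'er Condition.} Neither term in \eqref{eq:main} can be dropped. In particular, Cram\'er's condition on the $(\ell-1)$-dimensional marginals does not give a remainder of order $n^{-(\ell+1)/2}$.

\begin{thm}\label{thm:opt}
Let the $X_i$ be identically distributed, and let $\Delta_\ell$ be the left side of \eqref{eq:main}.
\begin{enumerate}
\item[(a)] Let the coordinates of $X_1$ be independent, with a fixed bounded absolutely continuous law of mean zero, variance one and nonzero third moment. Let $p\to\infty$ with $L=\log(ep)$ and $L^3\le n^{1-\epsilon}$. Then, for every $\ell$, $\liminf_n(n/L^3)^{(\ell+1)/2}\Delta_\ell>0$.
\item[(b)] For every $s\ge0$ there is a bounded law on $\R^{s+1}$ with invertible covariance that satisfies \emph{(C$_{s,\infty}$)} and has $\liminf_nn^{(s+1)/2}\Delta_\ell>0$ for every $\ell$.
\end{enumerate}
\end{thm}
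\begin{proof}See Appendix~\ref{app:opt}.\end{proof}

\paragraph{Consequences for the Bootstrap.} Let $X_1^*,\dots,X_n^*$ be drawn with replacement from the sample. Put $W^*=n^{-1/2}\sum_i(X_i^*-\bar X)$, and let $\widehat\Sigma$ be its conditional covariance.

\begin{thm}\label{thm:boot}
Let the $X_i$ be identically distributed with $\max_j\E\exp(|X_1(j)|/K)\le2$, and let $L=\log(epn)$.
\begin{enumerate}
\item[(a)] Under the assumptions of Theorem~\ref{thm:main}, with probability at least $1-Cn^{-\ell-1}$, the bound \eqref{eq:main} holds for the conditional law of $W^*$, with $\Psi_\ell$ computed from the sample cumulants.
\item[(b)] Assume $L^6\le n$, \emph{(C$_{1,\sqrt n}$)}, and \emph{(N$_k$)} for a universal integer $k$. Let $\widehat z_\alpha$ be the conditional $(1-\alpha)$-quantile of $\|W^*\|_\infty$, or that of $\|N(0,\widehat\Sigma)\|_\infty$. Then
\[
\big|\P(\|W\|_\infty\le\widehat z_\alpha)-(1-\alpha)\big|\le C(\alpha,K,b)\,\frac{\log^4(epn)}{n}.
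\]
\end{enumerate}
\end{thm}
\begin{proof}See Appendix~\ref{app:boot}.\end{proof}

Part (b) concerns the usual simultaneous intervals $\bar X(j)\pm\widehat z_\alpha/\sqrt n$. It is a high-dimensional counterpart of the higher-order accuracy of symmetric bootstrap intervals \citep{Hall88}. Berry--Esseen bounds alone give a coverage error of order $n^{-1/2}$.

\subsection{Sketch of the Proof of Theorem~\ref{thm:main}}\label{sec:sketch}

Expanding $\E f(W)$ is routine if $\|\nabla^rf\|_1\lesssim\Omega^r$ with $\Omega^3\ll\sqrt n$. Smoothing an indicator at scale $1/\Omega$, however, costs far more than the remainder in \eqref{eq:main}. We construct a smooth $f$ whose expectation is almost exactly that of the indicator.

\paragraph{Selecting the Coordinates that Matter:} A point lies in a rectangle if and only if its worst coordinate satisfies its constraint. We sample $m$ coordinates without replacement, with weights exponential in the size of the violation and at an inverse temperature $\beta$ slightly above $\sqrt L$. The probability $\pi_S(w)$ of selecting the tuple $S$ is smooth at scale $1/\beta$, and $\sum_S\pi_S=1$. The worst coordinate is missed only if $m+1$ coordinates are nearly tied. By (N$_k$), this has probability about $(\sqrt L/\beta)^m$, which is below any given power of $n$ for a large constant $m$. Thus
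\[
\one\{W\in A\}\approx\sum_S\pi_S(W)\,\one\{\text{the constraints in $S$ hold}\},
\]
and each discontinuous factor now involves only $m$ coordinates.

\paragraph{Removing High Frequencies:} We apply Fourier analysis to these $m$ coordinates alone. The weight $\pi_S$ depends on all $p$ coordinates, but a discrete integration by parts shows that it does not interfere with frequencies much larger than $\beta$. The bound is proportional to $\E\pi_S(W)$, so summing over the roughly $p^m$ tuples costs nothing. What remains is a function that is smooth at a scale $1/\Omega$, with $\Omega$ slightly above $\beta$.

\paragraph{Reduction to $s$-dimensional Marginals:} Under (C$_{s,T}$), the frequencies that escape this argument have at least $s+1$ components of order $\sqrt n$. They matter only where $s+1$ coordinates are within $n^{-1/2}$ of the boundary, and this has probability of order $(L/n)^{(s+1)/2}$. A band-limited majorant makes this precise.

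\paragraph{Expansion and Wrap-up:} We expand the smooth function to high order. The same reduction applies to every shift of $G$, so the terms of this expansion agree with derivatives of $F_A$ up to negligible errors. Finally, $\|\nabla^rF_A\|_1\lesssim L^{r/2}$ bounds the terms beyond order $\ell$.

\section{Comparison with the Result of \citet{Koike}}\label{sec:compare}

\citet{Koike} proves the expansion $\Psi_1$ with a remainder of order $\log^3p\,\log n/n$. He assumes that the smallest eigenvalue of $\Sigma$ is bounded below and that the summands have Stein kernels with light tails. He uses the expansion to establish second-order accuracy of wild and double wild bootstrap methods.

Theorem~\ref{thm:main} holds to every order, has no factor $\log n$, and replaces the smallest eigenvalue by sparse eigenvalues. Its smoothness assumption is also weaker. Suppose a centered variable $Y$ with variance $\sigma^2>0$ and characteristic function $\varphi$ has a Stein kernel $\tau\in L^2$. The identities $\E[Ye^{\ii uY}]=\ii u\,\E[\tau e^{\ii uY}]$ and $\E\tau=\sigma^2$ give
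\[
\sigma^2|\varphi(u)|\le\sigma/|u|+\|\tau\|_2\,(1-|\varphi(u)|^2)^{1/2},
\]
which implies Cram\'er's condition. In contrast, a non-degenerate law with finite support has no Stein kernel, yet it can satisfy (C$_{s,T}$), as in Theorem~\ref{thm:boot}(a). In fixed dimension, weakened Cram\'er conditions that admit discrete laws were used by \citet{AP} and \citet{Song}.

In two respects Koike's result is not contained in ours. It does not need the margin $n^{-\epsilon}$, and its dependence on the parameters of the model is explicit. We also claim no novelty for $\ell=0$, where \citet{CCKK26} need much less non-degeneracy.

\section{Conclusions and Future Directions}\label{sec:concl}

We have shown that Edgeworth expansions over rectangles remain valid in nearly the whole range $\log^3p\ll n$, and that their validity is governed by low-dimensional marginals. The following questions remain.
\begin{enumerate}
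\item The order of the Cram\'er condition is sharp, but the integer $k$ in (M$_k$) and (N$_k$) is large. We do not know its smallest value, or whether the margin $n^{-\epsilon}$ can be removed.
\item Condition (N$_k$) excludes nearly identical coordinates, such as fine discretizations of a continuous process. These call for a different argument.
\item Theorem~\ref{thm:boot}(b) treats the two-sided, unstudentized maximum. Studentized statistics and the iterated bootstrap would require expansions for smooth functions of means.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Constants $c,C>0$ depend only on $\ell,\epsilon,K,b$ and on the fixed integers in the statement at hand. They never depend on $n$, $p$, $L$ or the rectangle. Given centers $x_j\in\R$ and radii $\rho_j\in\R$, define the \emph{margins} and the enlarged rectangles by
\[
y_j(w)=|w(j)-x_j|-\rho_j,\qquad A_z=\{w:\max\nolimits_jy_j(w)\le z\}.
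\]
Let $y_{(1)}\ge y_{(2)}\ge\cdots$ be the ordered margins.

\subsection{Auxiliary Lemmas}

In this subsection $\max_j\Sigma_{jj}\le K$, which follows from (M$_3$).

\begin{lem}[Gaussian Rectangles]\label{lem:gauss}
Assume \emph{(N$_k$)}.
\begin{enumerate}
\item[(i)] As a function of the $2p$ endpoints $x_j^-<x_j^+$, the probability $\P(G\in\prod_j[x_j^-,x_j^+])$ is of class $C^{k-1}$, and $\|\nabla^r\cdot\|_1\le CL^{r/2}$ for $r<k$. If $\Sigma$ moves along a segment of such matrices with velocity $\dot\Sigma$, and $k\ge3$, then $\dot F_A=\frac12\dot\Sigma(\partial)F_A$.
\item[(ii)] For $l\le\min(k,p)$, all centers and radii, and every interval $I$,
\[
\P\big(y_{(1)}(G),\dots,y_{(l)}(G)\in I\big)\le C(|I|\sqrt L)^l.
\]
\end{enumerate}
\end{lem}
\begin{proof}
See Appendix~\ref{app:gauss}. For independent coordinates, (i) goes back to \citet{Bentkus} and \citet{AHT}. We use the normal cone argument of \citet{Nazarov}, which \citet{FKLZ} carried to derivatives of order three.
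\end{proof}

Let $\beta\ge1$ and $m\le p$, and put $u_j(w)=2e^{-\beta\rho_j}\cosh(\beta(w(j)-x_j))$. For an ordered tuple $S=(j_1,\dots,j_m)$ of distinct indices, define
\[
D_a=\sum_{j\notin\{j_1,\dots,j_{a-1}\}}u_j,\qquad \pi_S=\prod_{a=1}^m\frac{u_{j_a}}{D_a},\qquad \mathcal E=\sum_S\pi_S\frac{D_{m+1}}{D_1}.
\]
The $\pi_S$ are the probabilities of weighted sampling without replacement, so they sum to one. If $m=p$, then $\mathcal E=0$.

\begin{lem}[Selection]\label{lem:select}
\begin{enumerate}
\item[(i)] $\sum_S\pi_S\,\one\{\max_jy_j\text{ is not attained in }S\}\le(2m+1)\mathcal E$.
\item[(ii)] For every $r\ge0$, $\|\nabla^r\mathcal E\|_1\le C\beta^r\mathcal E$, and $\pi=\pi_S$ satisfies
\begin{equation}\label{eq:stable}
\sum_{l_1,\dots,l_r}\ \sup_{\|v\|_\infty\le1/\beta}|\partial_{l_1}\cdots\partial_{l_r}\pi(w+v)|\le C\beta^r\pi(w).
\end{equation}
\item[(iii)] Under \emph{(N$_{m+1}$)}, $\sup_y\E\,\mathcal E(G+y)\le Cn^2(\sqrt L/\beta)^m+Ce^{-n}$.
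\end{enumerate}
\end{lem}
\begin{proof}
See Appendix~\ref{app:select}. The case $m=1$ of (ii) is the stability property of the softmax used by \citet{CCK13}.
\end{proof}

\begin{lem}[Oscillation]\label{lem:osc}
Let $(X_i,\theta_i)\in\R^p\times\R$ be independent, with $2J\|X_i\|_\infty\le\sqrt n/\beta$ for an integer $J\ge1$. Let $\pi\ge0$ be bounded and satisfy \eqref{eq:stable} for $r\le J$. Put $\mathsf N^2=\sum_i(1-|\E e^{\ii\theta_i}|^2)$. Then
\[
\big|\E[\pi(W)e^{\ii(\theta_1+\dots+\theta_n)}]\big|\le C(\beta/\mathsf N)^J\,\E\pi(W).
\]
\end{lem}
\begin{proof}See Appendix~\ref{app:osc}.\end{proof}

The next lemma allows each $X_i$ to be accompanied by an extra coordinate $X_i(0)$, the pairs being independent. This is needed only for Theorem~\ref{thm:boot}(b).

\begin{lem}[Non-resonance]\label{lem:res}
Assume \emph{(N$_m$)}, \emph{(C$_{s,T}$)} with $T\ge1$ (and $T=1$ if $s=0$), and $\max_{0\le j\le p}\frac1n\sum_i\E|X_i(j)|^3\le K$. There is $\tau=\tau(m,K,b)\in(0,1)$ with the following property. Let $0\le\lambda\le\min(\tau,1/T)$. Let $t\in\R^m$ have $\|t\|_\infty\le2\tau T$ and at most $s$ entries of modulus larger than $2\tau$. For distinct $j_1,\dots,j_m\ge1$ and signs $\sigma_a$, put $\theta_i=\sum_at(a)\{\sigma_aX_i(j_a)-\lambda X_i(0)\}$. Then $\mathsf N\ge c\sqrt n\min(1,|t|)$.
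\end{lem}
\begin{proof}See Appendix~\ref{app:res}.\end{proof}

\begin{lem}[Smooth Expansion]\label{lem:smooth}
Let $\xi_1,\dots,\xi_n$ be independent and centered with $\|\xi_i\|_\infty\le\gamma/\Omega$, where $\gamma\le1$. Let $\Gamma$ be a centered Gaussian vector of the same dimension. Let $\kappa_r$ be the $r$-th cumulant tensor of $\sum_i\xi_i$ for $r\ge3$, and put
\[
\kappa_2=\mathrm{Cov}\Big(\sum_i\xi_i\Big)-\mathrm{Cov}(\Gamma),\qquad\mathcal K=\sum_{r=2}^R\frac{\kappa_r(\partial)}{r!}.
\]
Suppose $\|\kappa_r\|_\infty\le C\gamma\Omega^{-r}$ for $2\le r\le R$, and $\sup\|\nabla^rg\|_1\le C\Omega^r$ for $0\le r\le R^2+R+1$. Then
\[
\Big|\E g\Big(\sum_i\xi_i\Big)-\sum_{l=0}^R\frac1{l!}\E[\mathcal K^lg(\Gamma)]\Big|\le C'n\gamma^{R+1}.
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:smooth}. Expansions of this kind are classical \citep{GH,Barbour}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

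We prove a statement in which the rectangle may be enlarged by a small random amount.

\begin{prop}\label{prop}
Let $0\le s\le\ell$. There are integers $R\ge\ell+2$ and $k\ge R^2+4$, depending only on $\ell$ and $\epsilon$, for which the following holds. Let the independent centered vectors $(X_i(0),X_i)\in\R^{1+p}$ satisfy \emph{(M$_k$)}. Let the $X_i$ satisfy \emph{(N$_k$)} and \emph{(C$_{s,T}$)}, where $1\le T\le n^{s/2}$. Let
\[
0\le\lambda\le\min\Big\{\frac1T,\frac{n^{-\epsilon/2}}L\Big\},\qquad \min_j\rho_j>\lambda n^{\epsilon/4},\qquad Z=\frac\lambda{\sqrt n}\sum_iX_i(0).
\]
Put $F(y,z)=\P(G+y\in A_z)$. Define $\mathcal K$ as in Lemma~\ref{lem:smooth}, with $\xi_i=(X_i,\lambda X_i(0))/\sqrt n$ and $\Gamma=(G,0)$. Then
\begin{equation}\label{eq:prop}
\Big|\P(W\in A_Z)-\sum_{l=0}^R\frac1{l!}\mathcal K^lF(0,0)\Big|\le C\Big(\frac Ln\Big)^{(s+1)/2}+\frac{C\sqrt L}{T\sqrt n}.
\end{equation}
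\end{prop}

To deduce Theorem~\ref{thm:main}, take $\lambda=0$ and $T=n^{s/2}$. Then $\mathcal K=\sum_{r=3}^Rn^{1-r/2}\chi_r(\partial)/r!$, and $\|\chi_r\|_\infty\le CL^{r-3}$ by (M$_k$). By Lemma~\ref{lem:gauss}(i),
\begin{equation}\label{eq:monomial}
\Big|\prod_a\big\{n^{1-r_a/2}\chi_{r_a}(\partial)\big\}F_A(0)\Big|\le C(L^3/n)^{\sum_a(r_a-2)/2}.
\end{equation}
The monomials with $\sum_a(r_a-2)\le\ell$ add up to $\Psi_\ell(A)$, and the others are bounded by the first term of \eqref{eq:main}. This proves \eqref{eq:main} for compact rectangles with nonempty interior. The indicator of any nonempty rectangle is a pointwise limit of such indicators. Along this limit the relevant derivatives of $F_A$ converge, because those of the next order are uniformly bounded. Theorem~\ref{thm:main} follows.

We now prove the proposition. The left side of \eqref{eq:prop} is bounded for bounded $n$, so we may assume that $n$ exceeds any given constant.\\

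\noindent{\bf Choice of Parameters}: Put
\[
\eta=\epsilon/20,\qquad B=n^{1/2-\epsilon/4}L^{-1/2},\qquad\beta=n^\eta\sqrt L,\qquad\Omega=n^{2\eta}\sqrt L.
\]
Then $\Omega\le n^{1/6}$ and $B\Omega/\sqrt n\le n^{-\eta}$. Choose, in this order, an integer $R$ with $\eta(R+1)\ge\ell+2$, the numbers $N=R^2+2$ and $d=N(R+N+\ell+1)$, and an integer $m$ with $\eta m\ge d+2$. Finally, $k\ge m+N+2$ is taken large enough for the next step. If $p<m$, we replace $m$ by $p$.\\

\noindent{\bf Truncation}: Set $(X_i(0),X_i)$ to zero when its sup-norm exceeds $B/2$, and recenter. By the second part of (M$_k$), each of the following is at most $Cn^{R-\epsilon k/4}$: the probability that some vector is truncated, the shift of the normalized sum caused by recentering, and the change in any entry of $\Sigma$ or of an averaged cumulant of order at most $R$. By Lemma~\ref{lem:gauss}(i), the left side of \eqref{eq:prop} changes by at most this amount times a power of $n$ that depends only on $R$. For large $k$ the change is $O(n^{-\ell-1})$.

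Conditions (N$_k$) and (C$_{s,T}$) and the coordinate moment bounds persist, with other constants. The shift is absorbed into the centers and radii. We may therefore assume
\[
\|(X_i(0),X_i)\|_\infty\le B,\qquad\min_j\rho_j>\lambda n^{\epsilon/4}/2.
\]
Bernstein's inequality then gives $\P(Z<-\min_j\rho_j)\le Cn^{-d}$.\\

\noindent{\bf A Band-limited Sandwich}: Let $\psi$ be an even real Schwartz function whose Fourier transform equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Put $\psi_\Lambda(x)=\Lambda\psi(\Lambda x)$. We say that a bounded function $v$ on $\R$ has \emph{band} $\Lambda$ if $v*\psi_{2\Lambda}=v$.

Let $h=\frac12$ on $(-\infty,0]$ and $h=-\frac12$ on $(0,\infty)$, and put $h_\Lambda=h*\psi_\Lambda$. With $q=2\ell+4$ and $\mathrm{sinc}\,x=x^{-1}\sin x$, put
\[
\mu(x)=\mathrm{sinc}^q(x/q)+\mathrm{sinc}^q(x/q-1),\qquad\mu_\Lambda(x)=\mu(\Lambda x).
\]
Then $\mu(x)\asymp(1+|x|)^{-q}$, both $h_\Lambda$ and $\mu_\Lambda$ have band $\Lambda$, and $|h-h_\Lambda|\le C\mu_\Lambda$.

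For a function $v$ on $\R$, define the function of $(w,z)$
\[
[v]_j=\sum_{\sigma=\pm1}v\big(\sigma(w(j)-x_j)-\rho_j-z\big).
\]
If $z\ge-\rho_j$, at most one of the two arguments is positive, so $[h]_j=\one\{y_j(w)\le z\}$.

Take $\tau$ from Lemma~\ref{lem:res}, and put $\Omega_1=\tau\sqrt n$ and $\Omega_2=T\Omega_1$. Define
\[
P_j=[h_{\Omega_1}]_j,\quad Q_j=[h_{\Omega_2}-h_{\Omega_1}]_j,\quad U_j=[\mu_{\Omega_1}]_j,\quad U_j'=[\mu_{\Omega_2}]_j,\quad\bar P_j=P_j+C_0U_j.
\]
For $z\ge-\rho_j$ we have $|[h]_j-P_j|+|Q_j|\le CU_j$ and $|[h]_j-P_j-Q_j|\le CU_j'$. Since $[h]_j\ge0$, a large constant $C_0$ also ensures $\bar P_j\ge|P_j|+U_j$. Set
\[
H_S=\sum_{\substack{I\subset S\\|I|\le s}}\ \prod_{j\in I}Q_j\prod_{j\in S\setminus I}P_j,\qquad
\bar H_S=\sum_{\substack{I\subset S\\|I|=s+1}}\ \prod_{j\in I}U_j\prod_{j\in S\setminus I}\bar P_j+\sum_{l\in S}U_l'\prod_{j\in S\setminus\{l\}}\bar P_j.
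\]
Expand $\prod_{j\in S}[h]_j$ in products of the factors $P_j$ and $[h]_j-P_j$. The terms with more than $s$ factors of the second kind are bounded by a multiple of the first sum in $\bar H_S$. In the other terms, replacing $[h]_j-P_j$ by $Q_j$ costs at most a multiple of the second sum. With Lemma~\ref{lem:select}(i), we obtain for $z\ge-\min_j\rho_j$
\begin{equation}\label{eq:sandwich}
\Big|\one\{w\in A_z\}-\sum_S\pi_SH_S\Big|\le C\sum_S\pi_S\bar H_S+C\mathcal E.
\end{equation}
All functions in \eqref{eq:sandwich} are bounded by a constant for every $(w,z)$.\\

\noindent{\bf Removing High Frequencies}: Both $H_S$ and $\bar H_S$ are sums of boundedly many products $\prod_a[v_a]_{j_a}$. In each product, $v_a$ has a band $\Lambda_a\in\{\Omega_1,\Omega_2\}$, and at most $s$ of the $\Lambda_a$ exceed $\Omega_1$. (If $s=0$, then $\Omega_2=\Omega_1$.) Let a superscript $\flat$ indicate that every $v_a$ is replaced by $v_a*\psi_\Omega$. We claim that, for each such product $H$,
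\begin{equation}\label{eq:highfreq}
\big|\E[\pi_S(W)(H-H^\flat)(W,Z)]\big|\le Cn^{-d}\,\E\pi_S(W).
\end{equation}

Expanding the brackets, we may fix the signs $\sigma_a$. The term to be bounded is then $\E[\pi_S(W)(V*\Theta)(x^0+Y)]$, where $x^0\in\R^m$ is deterministic and
\[
V=\bigotimes_av_a,\qquad\Theta=\bigotimes_a\psi_{2\Lambda_a}-\bigotimes_a\psi_\Omega,\qquad Y=(\sigma_aW(j_a)-Z)_{a\le m}.
\]
The Fourier transform of $\Theta$ is bounded. It vanishes if $\|\omega\|_\infty\le\Omega/2$, and also outside $\prod_a[-2\Lambda_a,2\Lambda_a]$. On its support, Lemma~\ref{lem:res} with $t=\omega/\sqrt n$ gives $\mathsf N\ge c\Omega$. Since $B\beta/\sqrt n\to0$, Lemma~\ref{lem:osc} applies with any fixed $J$. Fourier inversion yields, for every $x\in\R^m$,
\[
\big|\E[\pi_S(W)\Theta(Y-x)]\big|\le C\Omega_2^m\,n^{-\eta J}\,\E\pi_S(W).
\]
Now write $(V*\Theta)(x^0+Y)=\int V(x^0+x)\Theta(Y-x)\,dx$. For large $J$, the region $\|x\|_\infty\le3n$ contributes at most $Cn^{-d}\E\pi_S(W)$. The remaining region does as well, because $\|Y\|_\infty\le2n$ and $\psi$ decays rapidly. This proves \eqref{eq:highfreq}.

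As $2\Omega\le\Omega_1$, we have $Q_j^\flat=0$ and $P_j^\flat=[h_\Omega]_j$. Define
\[
f=\sum_S\pi_SH_S^\flat=\sum_S\pi_S\prod_{j\in S}[h_\Omega]_j,\qquad\bar f=\sum_S\pi_S\bar H_S^\flat.
\]
Summing \eqref{eq:highfreq} over $S$ and using \eqref{eq:sandwich}, we get
\begin{equation}\label{eq:reduced}
|\P(W\in A_Z)-\E f(W,Z)|\le C|\E\bar f(W,Z)|+C\E\,\mathcal E(W)+Cn^{-d}.
\end{equation}

We need the same reduction for $G$. Apply Lemmas~\ref{lem:osc} and~\ref{lem:res}, with $\lambda=0$, to the array in which each $X_i$ is repeated independently $M$ times. This does not change the averaged assumptions. For fixed $\omega$ and $y$, letting $M\to\infty$ gives
\[
\Big|\E\big[\pi_S(G+y)e^{\ii\sum_a\omega(a)\sigma_aG(j_a)}\big]\Big|\le C(\beta/|\omega|)^J\,\E\pi_S(G+y)\qquad\text{for all }\omega\ne0.
\]
For $J>m$, the integral of $(\beta/|\omega|)^J$ over $\|\omega\|_\infty\ge\Omega/2$ is at most $C\Omega^mn^{-\eta J}$. Hence the proof of \eqref{eq:highfreq} applies at $(G+y,z)$ with all $v_a=h_\Lambda$, uniformly in $\Lambda\ge2\Omega$. After summing over $S$, the only extra term is $C\P(\|G\|_\infty>n)\le Ce^{-n}$. Let $\Lambda\to\infty$ and use parts (i) and (iii) of Lemma~\ref{lem:select}. This gives
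\begin{equation}\label{eq:gaussside}
\E\,\mathcal E(G+y)+|\E f(G+y,z)-F(y,z)|\le Cn^{-d}\qquad\text{for all }y\in\R^p,\ z>-\min_j\rho_j.
\end{equation}

\noindent{\bf Expansion of the Smooth Functions}: By Lemma~\ref{lem:select}(ii) and the Leibniz rule, each $g\in\{f,\bar f,\mathcal E\}$ satisfies $\|\nabla^rg\|_1\le C\Omega^r$ for every fixed $r$. Moreover,
\[
\|\kappa_2\|_\infty\Omega^2\le C\lambda\Omega^2\le Cn^{-\eta},\qquad\|\kappa_r\|_\infty\Omega^r\le C(L^3/n)^{(r-2)/2}n^{2\eta r}\le Cn^{-\eta}\quad(3\le r\le R).
\]
Lemma~\ref{lem:smooth} with $\gamma=n^{-\eta}$ therefore gives
\begin{equation}\label{eq:expanded}
\E g(W,Z)=\sum_{l=0}^R\frac1{l!}\E[\mathcal K^lg(G,0)]+O(n^{-\ell-1}).
\end{equation}
In addition, $|\mathcal K^lg|\le C\max_{r\le R^2}\Omega^{-r}\|\nabla^rg\|_1$ pointwise. For $g=\mathcal E$, this and \eqref{eq:gaussside} give $\E\,\mathcal E(W)\le Cn^{-\ell-1}$.

For $g=\bar f$, write $\langle x\rangle=(1+\Omega|x|)^{-q}$. If $\Lambda\ge\Omega$ and $r\ge0$, then
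\[
|(\mu_\Lambda*\psi_\Omega)^{(r)}(x)|\le C(\Omega/\Lambda)\Omega^r\langle x\rangle.
\]
For $\Omega|x|\le1$ this follows from $\int\mu_\Lambda\le C/\Lambda$. For $\Omega|x|>1$, split the convolution at $|x|/2$. Also, $|h_\Omega-h|\le C\langle\cdot\rangle$, and $|h_\Omega^{(r)}|\le C\Omega^r\langle\cdot\rangle$ for $r\ge1$. At $z=0$, both arguments in a bracket have modulus at least $|y_j|$. So the derivatives of order $r\ge0$ of $U_j^\flat$, $(U_j')^\flat$ and $\bar P_j^\flat$ at $z=0$ are bounded by $C\Omega^r$ times, respectively,
\[
(\Omega/\Omega_1)\langle y_j\rangle,\qquad(\Omega/\Omega_2)\langle y_j\rangle,\qquad\langle\max(y_j,0)\rangle.
\]

Put $M_l=\max(y_{(1)},-y_{(l)})\ge0$. If $y_{(1)}$ is attained in $S$, and $I\subset S$ has $l$ elements, then
\[
\prod_{j\in I}\langle y_j\rangle\prod_{j\in S\setminus I}\langle\max(y_j,0)\rangle\le\langle M_l\rangle,
\]
because some $j\in S$ has $y_j=y_{(1)}$ and some $j\in I$ has $y_j\le y_{(l)}$. With Lemma~\ref{lem:select}, it follows that
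\[
\Omega^{-r}\|\nabla^r\bar f(w,0)\|_1\le C\big\{\mathcal E+(\Omega/\Omega_1)^{s+1}\langle M_{s+1}\rangle+(\Omega/\Omega_2)\langle M_1\rangle\big\},
\]
where the middle term is absent if $p\le s$. The event $M_l\le\delta$ puts the top $l$ margins in $[-\delta,\delta]$. Lemma~\ref{lem:gauss}(ii) and $q>s+1$ thus give $\E\langle M_l(G)\rangle\le C(\sqrt L/\Omega)^l$ for $l\le s+1$. By \eqref{eq:expanded},
\begin{equation}\label{eq:majorant}
|\E\bar f(W,Z)|\le C(\sqrt L/\Omega_1)^{s+1}+C\sqrt L/\Omega_2+Cn^{-\ell-1}.
\end{equation}
This is at most a constant times the right side of \eqref{eq:prop}.\\

\noindent{\bf Wrap-up}: It remains to replace $\E f(G+y,z)$ by $F(y,z)$ in \eqref{eq:expanded}. Let $u(y,z)$ be their difference, and let $\mathcal B=\{(y,z):\|y\|_\infty\le1,\ |z|\le\lambda\}$. On $\mathcal B$ we have $|u|\le Cn^{-d}$ by \eqref{eq:gaussside}, and $\|\nabla^Nu\|_1\le Cn^N$ by Lemma~\ref{lem:gauss}(i).

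For $\phi\in C^N[-1,1]$, $r<N$ and $0<\delta\le1$, Taylor's formula gives the interpolation inequality
\[
|\phi^{(r)}(0)|\le C\big(\delta^{-r}\|\phi\|_\infty+\delta^{N-r}\|\phi^{(N)}\|_\infty\big).
\]
Apply it to $\phi(\theta)=u(\theta\zeta)$ with $\zeta\in\mathcal B$ and $\delta=n^{-d/N}$, and polarize. We obtain
\[
|\nabla^ru(0,0)[\zeta_1,\dots,\zeta_r]|\le Cn^{N-d/N}\qquad\text{for }r\le R^2\text{ and }\zeta_1,\dots,\zeta_r\in\mathcal B.
\]
Write the cumulants in terms of moments of independent copies. Then each $\kappa_r(\partial)$ is a linear combination, of total weight at most $Cn$, of averages of $r$-fold directional derivatives. The directions are values of the $\xi_i$ or of $(X_i/\sqrt n,0)$, and these lie in $\mathcal B$. Hence $|\mathcal K^lu(0,0)|\le Cn^{R+N-d/N}=Cn^{-\ell-1}$ for $l\le R$. Together with \eqref{eq:reduced}, \eqref{eq:expanded} and \eqref{eq:majorant}, this proves \eqref{eq:prop}.\qed

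\appendix

\section{Proof of Lemma~\ref{lem:gauss}}\label{app:gauss}

First let $\Sigma$ be invertible, with Gaussian density $\phi$, and let $A=\prod_j[x_j^-,x_j^+]$. A face $\mathsf f$ of $A$ fixes the coordinates in a set $S$ at values $x_{\mathsf f}=(x_j^{\sigma_j})_{j\in S}$, where the $\sigma_j$ are signs. Let $\nu_{\mathsf f}$ be the integral of $\phi$ over $\mathsf f$. For $S=\emptyset$ this is $\P(G\in A)$. Define
\[
\mathcal D(r,l,q)=\sum_{\mathsf f:\,|S|=r}(1+|x_{\mathsf f}|)^q\,\|\nabla^l\nu_{\mathsf f}\|_1,
\]
with derivatives taken in the $2p$ endpoints. We show by induction on $l$ that
\begin{equation}\label{eq:faces}
\mathcal D(r,l,q)\le CL^{(r+l+q)/2}\qquad\text{for }r+l\le k\text{ and every fixed }q\ge0.
\end{equation}

Let $l=0$. Consider the set $\mathcal C_{\mathsf f}$ of points $v=w+\sum_{j\in S}u_j\sigma_j\Sigma e_j$, with $w$ in the relative interior of $\mathsf f$ and all $u_j>0$. These sets are disjoint, because $w$ is the point of $A$ nearest to $v$ for the inner product $\langle\cdot,\Sigma^{-1}\cdot\rangle$. The parametrization has Jacobian $\det\Sigma_{SS}\ge b^r$. With $\tilde u=(u_j\sigma_j)_{j\in S}$,
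\[
\phi(v)=\phi(w)\exp\big(-\langle\tilde u,x_{\mathsf f}\rangle-\tfrac12\tilde u^\top\Sigma_{SS}\tilde u\big).
\]
Integrating over $0<u_j<(1+|x_{\mathsf f}|)^{-1}$ gives $\P(G\in\mathcal C_{\mathsf f})\ge c\,\nu_{\mathsf f}(1+|x_{\mathsf f}|)^{-r}$. Hence the faces with $|x_{\mathsf f}|\le C_1\sqrt L$ contribute at most $CL^{(r+q)/2}$. There are at most $(2p)^r$ other faces. For each of them, $\nu_{\mathsf f}$ is bounded by the density of $(G(j))_{j\in S}$ at $x_{\mathsf f}$, and so by $C\exp(-c|x_{\mathsf f}|^2)$. For large $C_1$ they contribute $O(1)$.

For the induction step, let $\mathsf f_j^\pm$ be the two subfaces of $\mathsf f$ that also fix a coordinate $j\notin S$. Then $\partial\nu_{\mathsf f}/\partial x_j^\pm=\pm\nu_{\mathsf f_j^\pm}$. Integrating the rows $S$ of the identity $\Sigma\nabla\phi(w)=-w\phi(w)$ over $\mathsf f$ gives
\[
\Sigma_{SS}\nabla_{x_{\mathsf f}}\nu_{\mathsf f}=-x_{\mathsf f}\nu_{\mathsf f}-\sum_{j\notin S}\Sigma_{Sj}\big(\nu_{\mathsf f_j^+}-\nu_{\mathsf f_j^-}\big).
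\]
The function $\nu_{\mathsf f}$ does not depend on the remaining endpoints. The entries of $\Sigma_{SS}^{-1}$ and $\Sigma$ are bounded, and each subface arises from $r+1$ faces. Differentiating $l$ more times therefore yields
\[
\mathcal D(r,l+1,q)\le C\{\mathcal D(r,l,q+1)+\mathcal D(r,l-1,q)+\mathcal D(r+1,l,q)\},
\]
with the middle term absent if $l=0$. This proves \eqref{eq:faces}. The case $r=q=0$ is the bound in (i), and the formula for $\dot F_A$ is the heat equation.

For (ii), give the coordinates independent uniform colors from $\{1,\dots,l\}$. With probability $l!/l^l$, the top $l$ margins receive distinct colors. In that case, if they lie in $I$, the largest margin of each color lies in $I$. Fix a coloring that uses all colors. The vector of the $l$ color maxima has a density. At a point $(z_1,\dots,z_l)$, this density is a sum of $\nu_{\mathsf f}$ over distinct faces, with $|S|=l$, of the rectangle whose radii are $\rho_j+z_{\mathrm{color}(j)}$. By \eqref{eq:faces} it is at most $CL^{l/2}$, which proves (ii).

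For singular $\Sigma$, apply the above to $\Sigma+\delta I_p$ and let $\delta\to0$. Rectangle probabilities converge, since each $G(j)$ has a density. The Arzel\`a--Ascoli theorem gives convergence of the derivatives of order less than $k$. Part (ii) passes to the limit for open $I$, and hence holds for all $I$.\qed

\section{Proof of Lemma~\ref{lem:select}}\label{app:select}

Note that $e^{\beta y_j}\le u_j\le2e^{\beta y_j}$. If the largest margin is not attained in $S$, then $u_j\le2D_{m+1}$ for all $j\in S$. Hence $D_1\le(2m+1)D_{m+1}$, which gives (i).

For (ii), let $|||\pi|||_r$ denote the left side of \eqref{eq:stable}. These seminorms obey the Leibniz rule. Each of $u_{j_a}$ and $D_a$ is a sum $D$ of some of the $u_j$, and $u_j$ depends only on $w(j)$, with $|u_j^{(r)}|\le\beta^ru_j$. So $|||D|||_r\le e\beta^rD(w)$. The identity $\nabla(1/D)=-D^{-2}\nabla D$ and induction on $r$ give $|||1/D|||_r\le C\beta^r/D(w)$. Taking products proves \eqref{eq:stable} for $\pi_S$ and for $\pi_SD_{m+1}/D_1$. Summing the latter over $S$ gives the bound for $\mathcal E$.

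For (iii), we may assume $m<p$ and absorb $y$ into the centers. Let $E_j$ be independent standard exponential variables, and put $t_j=E_j/u_j(w)$. Order them as $t_{(1)}<t_{(2)}<\cdots$, with $t_{(0)}=0$. By lack of memory, the first $m$ indices form the tuple $S$ with probability $\pi_S(w)$. Given $S$, the variables $E_a'=D_a(t_{(a)}-t_{(a-1)})$, $a\le m+1$, are independent standard exponentials. Since $D_a\ge D_{m+1}$,
\[
\frac{t_{(1)}}{t_{(m+1)}}\ge\frac{D_{m+1}}{D_1}\cdot\frac{E_1'}{E_1'+\dots+E_{m+1}'},\qquad\text{so}\qquad\mathcal E(w)\le(m+1)\,\E\frac{t_{(1)}}{t_{(m+1)}}.
\]
Put $y_j'=y_j-\beta^{-1}\log E_j$ and $\Delta=y_{(1)}'-y_{(m+1)}'$. Then $t_{(1)}/t_{(m+1)}\le2e^{-\beta\Delta}$.

Now take $w=G$ and condition on the $E_j$, so that the $y_j'$ are margins for other radii. On the event $\|G\|_\infty\le n$, the value $y_{(1)}'$ lies in a fixed interval of length $2n$. For $\delta\le1$, cover this range by $O(n/\delta)$ overlapping intervals of length $2\delta$. Lemma~\ref{lem:gauss}(ii) gives
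\[
\P(\Delta\le\delta)\le Cn\delta^mL^{(m+1)/2}+\P(\|G\|_\infty>n),
\]
and this bound is trivial for $\delta>1$. Integrate it against $\beta e^{-\beta\delta}d\delta$, and use $L\le n$ and $\P(\|G\|_\infty>n)\le Ce^{-n}$.\qed

\section{Proof of Lemma~\ref{lem:osc}}\label{app:osc}

We may assume $\mathsf N\ge1$. Put $e_i=e^{\ii\theta_i}$, $\varphi_i=\E e_i$ and $N_i^2=1-|\varphi_i|^2=\E|e_i-\varphi_i|^2$. For $0\le t\le1$, define
\[
\phi(t)=\E\Big[\pi(W)\prod_{i=1}^n\{t\varphi_i+(1-t)e_i\}\Big].
\]
We must bound $\phi(0)$. The $i$-th factor has modulus at most $1-t(1-|\varphi_i|)\le e^{-tN_i^2/2}$.

For $r\le J$, $\phi^{(r)}(t)$ is a sum over ordered tuples of distinct indices $i_1,\dots,i_r$, in which the corresponding factors are replaced by $\varphi_{i_a}-e_{i_a}$. These new factors are independent and centered. So $\pi(W)$ may be replaced by its mixed difference
\[
\sum_{I\subset\{1,\dots,r\}}(-1)^{r-|I|}\,\pi\Big(W'+\frac1{\sqrt n}\sum_{a\in I}X_{i_a}\Big),\qquad W'=W-\frac1{\sqrt n}\sum_aX_{i_a}.
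\]
For $\mathbf l=(l_1,\dots,l_r)$ and $\delta>0$, let $\pi_{\mathbf l}^\delta(w)$ be the supremum of $|\partial_{l_1}\cdots\partial_{l_r}\pi|$ over the sup-norm ball of radius $\delta/\beta$ about $w$. The mixed difference is at most $n^{-r/2}\sum_{\mathbf l}\pi_{\mathbf l}^{1/2}(W')\prod_a|X_{i_a}(l_a)|$ in modulus. Here $W'$ is independent of the pairs $(X_{i_a},\theta_{i_a})$, and $\pi_{\mathbf l}^{1/2}(W')\le\pi_{\mathbf l}^1(W)$. By the Cauchy--Schwarz inequality, for every $j$,
\[
\sum_i\E\big[|X_i(j)|\,|e_i-\varphi_i|\big]\le\sqrt{Kn}\,\mathsf N.
\]
Summing over the tuples and using \eqref{eq:stable}, we find
\[
|\phi^{(r)}(t)|\le C(\beta\mathsf N)^re^{-t\mathsf N^2/2}\,\E\pi(W).
\]
Taylor's formula about $t=1$ now gives
\[
|\phi(0)|\le\sum_{r<J}|\phi^{(r)}(1)|+\int_0^1t^{J-1}|\phi^{(J)}(t)|\,dt\le C(\beta/\mathsf N)^J\,\E\pi(W).\qed
\]

\section{Proof of Lemma~\ref{lem:res}}\label{app:res}

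For real variables $\theta=(\theta_i)$ with independent copies $\theta_i'$, put
\[
\bar N(\theta)^2=\frac1n\sum_i\big(1-|\E e^{\ii\theta_i}|^2\big)=\frac1{2n}\sum_i\E\big|e^{\ii\theta_i}-e^{\ii\theta_i'}\big|^2.
\]
Then $\bar N$ is even and subadditive, and $\bar N(\theta)^2\le n^{-1}\sum_i\mathrm{Var}(\theta_i)$. Let $\bar N(t)$ be its value at $(\sum_at(a)\sigma_aX_i(j_a))_i$. The part of $\theta$ that involves $X_i(0)$ changes $\bar N$ by at most $C\lambda|t|$.

The inequality $1-\cos x\ge x^2/2-|x|^3/6$ and (N$_m$) give $\bar N(t)^2\ge b|t|^2-C|t|^3$. This is at least $b|t|^2/2$ when $|t|\le\tau_0$, for some $\tau_0=\tau_0(m,K,b)\le1$. Since $\lambda\le\tau$, the lemma follows in this case if $\tau$ is small.

Now let $|t|>\tau_0$, and require $4\tau\sqrt m\le\tau_0$. Then $T>2$. Let $t'$ consist of the entries of $t$ with modulus larger than $2\tau$. It is $s$-sparse, $|t-t'|\le2\tau\sqrt m$, and $\tau_0/2\le|t'|\le T$. So there is a positive integer $M\le1+2/\tau_0$ with $1\le|Mt'|\le T$. By (C$_{s,T}$), $\bar N(t')\ge\bar N(Mt')/M\ge\sqrt b/M$. Finally, $\bar N(t-t')\le C\tau$ and $\lambda|t|\le C\tau$. For small $\tau$, we conclude that $\bar N(\theta)\ge c$.\qed

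\section{Proof of Lemma~\ref{lem:smooth}}\label{app:smooth}

Let $\xi$ be bounded and centered, with cumulant tensors $c_r$. If $g$ is a polynomial of degree at most $R$, then
\[
\E\langle\xi,\nabla g(\xi)\rangle=\sum_{r=2}^R\frac1{(r-1)!}\E[c_r(\partial)g(\xi)].
\]
This follows by comparing Taylor coefficients in $\langle v,\nabla M(v)\rangle=M(v)\langle v,\nabla\log M(v)\rangle$, where $M(v)=\E e^{\langle v,\xi\rangle}$. For general $g$, subtract the Taylor polynomial at $0$. If $\|\xi\|_\infty\le\delta$, then $\|c_r\|_\infty\le C\delta^r$, and the identity holds up to an error $C\delta^{R+1}\sup\|\nabla^{R+1}g\|_1$.

Put $\Xi_t=t\sum_i\xi_i+\sqrt{1-t^2}\,\Gamma$, with $\Gamma$ independent of the $\xi_i$, and $\mathcal K_t=\sum_{r=2}^R(1-t^r)\kappa_r(\partial)/r!$. Apply the identity to each $\xi_i$ conditionally on the other variables, and integrate by parts in $\Gamma$. This gives
\[
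\frac d{dt}\E g(\Xi_t)=-\E[\dot{\mathcal K}_tg(\Xi_t)]+O(n\gamma^{R+1}).
\]
The same holds with $g$ replaced by $\mathcal K_{t'}^lg$, for fixed $t'$ and $l\le R$, since this function satisfies the required derivative bounds. The resulting sum telescopes:
\[
\frac d{dt}\sum_{l=0}^R\frac1{l!}\E[\mathcal K_t^lg(\Xi_t)]=-\frac1{R!}\E[\dot{\mathcal K}_t\mathcal K_t^Rg(\Xi_t)]+O(n\gamma^{R+1})=O(n\gamma^{R+1}).
\]
Integrate over $[0,1]$, noting that $\mathcal K_0=\mathcal K$ and $\mathcal K_1=0$.\qed

\section{Proof of Theorem~\ref{thm:opt}}\label{app:opt}

(a) Put $l=\ell+1$. The assumptions of Theorem~\ref{thm:main} hold at every order. Applying it with both of its integers equal to $l$, it suffices to find $A$ with $|\mathcal P_lF_A(0)|\ge cL^{3l/2}$. Every monomial of $\mathcal P_l$ other than $(\chi_3(\partial)/6)^l/l!$ has bounded coefficients and at most $3l-2$ derivatives. By Lemma~\ref{lem:gauss}(i), these monomials contribute $O(L^{3l/2-1})$. Also, $\chi_3(\partial)$ is a nonzero multiple of $\sum_j\partial_j^3$.

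Let $\Phi$ be the standard normal distribution function. Take $A=(-\infty,x]^p$, where $p(1-\Phi(x))=\nu$ is fixed, so that $x^2\sim2L$. Then $F_A(y)=\prod_j\Phi(x-y(j))$. For $r\ge1$, the $r$-th derivative of $u\mapsto\Phi(x-u)$ at $0$ is $-(1+o(1))x^r\nu/p$. Grouping equal indices gives
\[
\Big(\sum_j\partial_j^3\Big)^lF_A(0)=x^{3l}\Big\{e^{-\nu}\sum_{a=1}^lS(l,a)(-\nu)^a+o(1)\Big\},
\]
where $S(l,a)$ counts the partitions of $l$ objects into $a$ blocks. The sum is nonzero for small $\nu>0$.

(b) Let $U_1,\dots,U_s$ be uniform on $[-1,1]$ and $\zeta$ uniform on $\{-1,1\}$, all independent. Take $X=(U_1,\dots,U_s,\zeta-\sum_aU_a)$. Its covariance is invertible. Any $s$ of its coordinates have a joint density, so (C$_{s,\infty}$) holds by the Riemann--Lebesgue lemma. However, $\sum_jW(j)\in n^{-1/2}\mathbb Z$. Hence the cube $A=[\delta,2\delta]^{s+1}$ with $\delta=1/(3(s+1)\sqrt n)$ has $\P(W\in A)=0$. The Edgeworth density converges to the Gaussian density uniformly near $0$, so $\Psi_\ell(A)\ge c\delta^{s+1}$ for large $n$.\qed

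\section{Proof of Theorem~\ref{thm:boot}}\label{app:boot}

We may assume that $n$ is large. We use the following bound \citep[Theorem~3.1]{KC}. If $Y_1,\dots,Y_n$ are independent and identically distributed with $\E\exp(|Y_1|^{1/a})\le2$, where $a\ge1$, then for $t\ge1$,
\[
\P\big(|\bar Y-\E Y_1|>C_a(\sqrt{t/n}+t^a/n)\big)\le2e^{-t}.
\]

(a) By this bound and a union bound, with probability at least $1-Cn^{-\ell-1}$,
\begin{equation}\label{eq:good}
\max_i\|X_i\|_\infty\le CL,\qquad\max_j\frac1n\sum_i|X_i(j)|^3\le C,\qquad\|\bar X\|_\infty+\|\widehat\Sigma-\Sigma\|_\infty\le C\sqrt{L/n}.
\end{equation}
On this event, the centered empirical law satisfies (M$_k$) and (N$_k$) with other constants. The empirical and true characteristic functions are then $CL$-Lipschitz on each $s$-dimensional coordinate subspace. The $s$-sparse vectors with $|t|\le n^{s/2}$ have a $1/n$-net with at most $e^{CL}$ points. By Hoeffding's inequality on this net, the two functions differ by at most $b/2$ at all such $t$, except with probability $4e^{CL-cn}$. So (C$_{s,T}$) holds with $b/2$, and Theorem~\ref{thm:main} applies conditionally.

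(b) Take $\epsilon=1/3$ and $s=\ell=1$. Write $F(y,z)=\P(\|G+y\|_\infty\le z)$ and $F_0(z)=F(0,z)$. Let $z_\alpha$ solve $F_0(z_\alpha)=1-\alpha$, and put $D=F_0'(z_\alpha)$. Since $F_0(z)\le\P(|G(1)|\le z)\le Cz$, we have $z_\alpha\ge c$. The Gaussian isoperimetric inequality \citep{Borell} gives
\[
F_0(z_\alpha+t)\ge\Phi\big(\Phi^{-1}(1-\alpha)+t/\max\nolimits_j\Sigma_{jj}^{1/2}\big)\qquad(t>0),
\]
so $D\ge c$. Define
\[
V_i=-\frac1{2D}\,(X_iX_i^\top-\Sigma)(\partial_y)F(0,z_\alpha),\qquad\bar V=\frac1n\sum_iV_i.
\]
By Lemma~\ref{lem:gauss}(i) and Minkowski's inequality, $V_i/L$ is centered and its moments of any fixed order are bounded. On the event \eqref{eq:good}, $|\bar V|\le C_1L^{3/2}/\sqrt n$.

Let $\widehat F_0$ be either of the two bootstrap distribution functions, and work on the event of part (a). The first correction term vanishes for symmetric rectangles. Hence $\widehat F_0(z)$ differs from $\P(\|N(0,\widehat\Sigma)\|_\infty\le z)$ by at most $CL^3/n$. Expanding to second order in the covariance with Lemma~\ref{lem:gauss}(i) gives
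\[
\widehat F_0(z)=F_0(z)+\tfrac12(\widehat\Sigma-\Sigma)(\partial_y)F(0,z)+O(L^3/n).
\]
A further expansion in $z$ shows that, for $|z-z_\alpha|\le(C_1+1)L^{3/2}/\sqrt n$,
\[
\widehat F_0(z)=1-\alpha+D(z-z_\alpha-\bar V)+O(L^4/n).
\]
Put $\varrho=C_2L^4/(nD)$ with $C_2$ a large constant. As $L^6\le n$, we have $\varrho\le L^{3/2}/\sqrt n$ for large $n$. Evaluating the last display at $z=z_\alpha+\bar V\pm\varrho$ gives $|\widehat z_\alpha-z_\alpha-\bar V|\le\varrho$. Up to $O(n^{-2})$, the coverage probability therefore lies between the two numbers $\P(\|W\|_\infty\le z_\alpha\pm\varrho+\bar V)$.

Apply Proposition~\ref{prop} with $x_j=0$, $\rho_j=z_\alpha\pm\varrho$, $X_i(0)=V_i/L$, $\lambda=L/\sqrt n$ and $T=1/\lambda$. Its hypotheses hold, $Z=\bar V$, and the right side of \eqref{eq:prop} is $O(L^{3/2}/n)$. Split each $\kappa_r(\partial)$ according to the number $a$ of derivatives in $y$. As in \eqref{eq:monomial}, a product of such pieces applied to $F$ is bounded by a constant times the product of their sizes, where a piece has size
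\[
\lambda^{2-a}L\quad(r=2,\ a\le1),\qquad\lambda^{r-a}(L^3/n)^{(r-2)/2}\quad(r\ge3).
\]
The piece $(r,a)=(2,2)$ is zero. Every size is at most $L^2/\sqrt n$, and all are at most $L^4/n$ except for $(r,a)=(2,1)$ and $(3,3)$. These two pieces contain an odd number of derivatives in $y$. Applied alone they give zero at $y=0$, because $F$ is even in $y$. Consequently,
\[
\P(\|W\|_\infty\le z_\alpha\pm\varrho+\bar V)=F_0(z_\alpha\pm\varrho)+O(L^4/n)=1-\alpha+O(D\varrho+L\varrho^2+L^4/n).
\]
The last error is $O(L^4/n)$, which proves (b).\qed

\begin{thebibliography}{99}
\bibitem[Anderson et al.(1998)]{AHT} Anderson, N.~H., Hall, P. and Titterington, D.~M. (1998). Edgeworth expansions in very-high-dimensional problems. \emph{J. Statist. Plann. Inference} 70.
\bibitem[Angst and Poly(2017)]{AP} Angst, J. and Poly, G. (2017). A weak Cram\'er condition and application to Edgeworth expansions. \emph{Electron. J. Probab.} 22.
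\bibitem[Aronow and Lopatto(2026)]{AL} Aronow, P.~M. and Lopatto, P. (2026). Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.
\bibitem[Barbour(1986)]{Barbour} Barbour, A.~D. (1986). Asymptotic expansions based on smooth functions in the central limit theorem. \emph{Probab. Theory Related Fields} 72.
\bibitem[Bentkus(1990)]{Bentkus} Bentkus, V. (1990). Smooth approximations of the norm and differentiable functions with bounded support in Banach space $l_\infty^k$. \emph{Lithuanian Math. J.} 30.
\bibitem[Bhattacharya and Rao(1976)]{BR} Bhattacharya, R.~N. and Rao, R.~R. (1976). \emph{Normal Approximation and Asymptotic Expansions}. Wiley.
\bibitem[Borell(1975)]{Borell} Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30.
\bibitem[Chernozhukov et al.(2013)]{CCK13} Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \emph{Ann. Statist.} 41.
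\bibitem[Chernozhukov et al.(2017)]{CCK17} Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. \emph{Ann. Probab.} 45.
\bibitem[Chernozhukov et al.(2022)]{CCKK22} Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2022). Improved central limit theorem and bootstrap approximations in high dimensions. \emph{Ann. Statist.} 50.
\bibitem[Chernozhukov et al.(2023)]{CCK23} Chernozhukov, V., Chetverikov, D. and Koike, Y. (2023). Nearly optimal central limit theorem and bootstrap approximations in high dimensions. \emph{Ann. Appl. Probab.} 33.
\bibitem[Chernozhukov et al.(2026)]{CCKK26} Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
\bibitem[Fang et al.(2023)]{FKLZ} Fang, X., Koike, Y., Liu, S.-H. and Zhao, Y.-K. (2023). High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.
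\bibitem[Gao and Zhang(2026)]{GZ} Gao, Z. and Zhang, W. (2026). Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.
\bibitem[G\"otze and Hipp(1978)]{GH} G\"otze, F. and Hipp, C. (1978). Asymptotic expansions in the central limit theorem under moment conditions. \emph{Z. Wahrsch. Verw. Gebiete} 42.
\bibitem[Hall(1988)]{Hall88} Hall, P. (1988). On symmetric bootstrap confidence intervals. \emph{J. Roy. Statist. Soc. Ser. B} 50.
\bibitem[Hall(1992)]{Hall92} Hall, P. (1992). \emph{The Bootstrap and Edgeworth Expansion}. Springer.
\bibitem[Koike(2024)]{Koike} Koike, Y. (2024). High-dimensional bootstrap and asymptotic expansion. arXiv:2404.05006.
\bibitem[Kuchibhotla and Chakrabortty(2022)]{KC} Kuchibhotla, A.~K. and Chakrabortty, A. (2022). Moving beyond sub-Gaussianity in high-dimensional statistics: applications in covariance estimation and linear regression. \emph{Inf. Inference} 11.
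\bibitem[Kuchibhotla and Rinaldo(2020)]{KR} Kuchibhotla, A.~K. and Rinaldo, A. (2020). High-dimensional CLT for sums of non-degenerate random vectors: $n^{-1/2}$-rate. arXiv preprint.
\bibitem[Lopes(2022)]{Lopes} Lopes, M.~E. (2022). Central limit theorem and bootstrap approximation in high dimensions: near $1/\sqrt n$ rates via implicit smoothing. \emph{Ann. Statist.} 50.
\bibitem[Lopes and Masini(2026)]{LM} Lopes, M.~E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
\bibitem[Nazarov(2003)]{Nazarov} Nazarov, F. (2003). On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807. Springer.
\bibitem[Song(2018)]{Song} Song, K. (2018). A uniform-in-$P$ Edgeworth expansion under weak Cram\'er conditions. arXiv preprint.
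\end{thebibliography}

\end{document}
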